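\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
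\renewcommand{\Im}{\operatorname{Im}}

\title[Infinite growth of Sobolev norms on generic manifolds]{Infinite growth of Sobolev norms for the Morse wave equation on generic compact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the semilinear wave equation with the Morse potential on a closed Riemannian manifold of dimension $d\ge2$. We prove that, if the frequencies of the linear equation are rationally independent, there are smooth solutions, global in forward time, whose gradient is unbounded in $H^{s-1}$ for every $s\ge4d+7$. The hypothesis holds for a generic metric on any closed manifold. This answers Bourgain's question on unbounded Sobolev orbits for an autonomous equation with a local analytic nonlinearity, in geometries with no symmetries and no resonances. The solutions remain close, in a lower norm, to functions which are constant in space. Their mean performs infinitely many long excursions, and the lengths of these excursions steer the energy towards high frequencies.
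\end{abstract}

\maketitle

\section{Introduction}

A nonlinear wave confined to a compact domain cannot disperse, and one expects that it can send energy to arbitrarily small scales, whatever the shape of the domain. The rigorous constructions of such behavior, however, rest on exact or very precise resonances between explicitly known modes. On a typical Riemannian manifold the modes are not known and there are no resonances. In this paper we construct solutions with unbounded Sobolev norms in that situation, by a mechanism which takes advantage of the absence of resonances.

\medskip
\noindent{\bf 1.1. The equation and its parabolic orbit.}
Let $(M,g)$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$. We consider real solutions of
\begin{equation}\label{NLW}\tag{NLW}
\partial_t^2u-\Delta u+W'(u)=0,\qquad W(u)=\tfrac12e^{-2u}-e^{-u}.
\end{equation}
The function $W$ is the Morse potential, and \eqref{NLW} is a continuum version of the Peyrard--Bishop model \cite{PB89}. It describes a membrane which a substrate attracts from afar and repels at short distance. The energy
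\begin{equation}\label{energy}
\int_M\Big(\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2+W(u)\Big)
\end{equation}
is conserved. Since $W\ge-1/2$, it controls $\partial_tu$ and $\nabla u$ in $L^2$.

On every manifold, \eqref{NLW} has the spatially constant solution
\begin{equation}\label{q}
q(t)=\log\frac{1+t^2}{2}.
\end{equation}
It comes from $+\infty$, turns at $t=0$, and goes back to $+\infty$ with zero limiting speed. As in celestial mechanics, we call such motions \emph{parabolic}. Our solutions follow $q$ infinitely many times.

\medskip
\noindent{\bf 1.2. Unbounded orbits and the geometry of the domain.}
Bourgain \cite{Bou00} asked whether Hamiltonian equations on compact domains, in particular the cubic Schr\"odinger equation on a torus, have solutions whose Sobolev norms above the energy level are unbounded in time. He had obtained such solutions for a wave equation with a specially modified linear spectrum \cite{Bou96}. For the cubic Schr\"odinger equation on the square two-torus, growth by an arbitrary finite amount was proved in \cite{CKSTT10}, with time estimates in \cite{GK15}. Unbounded orbits were then found for truncated nonlinearities \cite{Han14}, on the product of a line with a torus \cite{HPTV15}, and for the Szeg\H{o} equation \cite{GG17}. Chen recently obtained them for the half-wave equation on the circle \cite{Che26a} and for the cubic Schr\"odinger equation on the square torus itself \cite{Che26b}.

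Much less is known once the Fourier basis is lost. Bambusi, Guardia and Langella \cite{BGL26} proved finite growth on the torus with a multiplicative potential. Kehle and Moschidis \cite{KM26} proved finite growth for a quasilinear wave equation on Schwarzschild--AdS, and on generic members of a family of rotationally symmetric perturbations of the hemisphere. On general closed manifolds the available results go in the opposite direction: they give upper bounds \cite{PTV17} or long times of existence \cite{BBGI25}. We know of no published construction of an unbounded orbit for an autonomous equation with a smooth local nonlinearity on a closed manifold with a generic metric.

\medskip
\noindent{\bf 1.3. Statement of results.}
Let $0<\om_1^2\le\om_2^2\le\cdots$ be the nonzero eigenvalues of $-\Delta$, repeated according to multiplicity. We call $g$ \emph{nonresonant} if the numbers $\om_k$ are linearly independent over $\mathbb Q$. We write $\av f$ for the mean of $f$ on $M$, and $\Pi f=f-\av f$.

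\begin{theorem}\label{thm:main}
Let $g$ be nonresonant. Let $\delta>0$, and let $\cO$ be a neighborhood of $(q(0),0)$ in $C^\infty(M)\times C^\infty(M)$. Then \eqref{NLW} has a solution $u\in C^\infty([0,\infty)\times M)$ with $(u,\partial_tu)(0)\in\cO$ such that
\begin{enumerate}
\item $\displaystyle\sup_{t\ge0}\big(\|\Pi u(t)\|_{H^{d+1}}+\|\Pi\partial_tu(t)\|_{H^d}\big)\le\delta$;
\item for every $s\ge4d+7$,
\[
\limsup_{t\to+\infty}\big(\|\Pi u(t)\|_{H^s}+\|\Pi\partial_tu(t)\|_{H^{s-1}}\big)=+\infty.
\]
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:generic}
On every closed connected manifold of dimension $d\ge2$, the nonresonant metrics form a residual set in the $C^\infty$ topology.
\end{proposition}

\noindent{\bf 1.4. Comments on Theorem \ref{thm:main}.}
\begin{enumerate}
\item Nothing is assumed about the geodesic flow, the eigenfunctions or the size of the small divisors. For instance, the theorem applies to a generic negatively curved metric.

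\item \emph{Why is the mean removed?} The mean of our solutions is unbounded, as is $q$ itself, and this has nothing to do with a cascade. The norms in the theorem ignore it. By statement (1), the growth in statement (2) can only come from frequencies tending to infinity.

\item \emph{What is special about the nonlinearity?} It switches itself off when the mean is large, so the other modes evolve freely for as long as we wish. Polynomial nonlinearities do not have this property. The question for the cubic Schr\"odinger and Klein--Gordon equations on a generic manifold is not settled here.

\item The proof gives no rate of growth. The threshold $4d+7$ is not optimized, and our argument does not reach $s$ close to $1$.

\item Repeated excursions near a parabolic orbit are the oscillatory motions of the Sitnikov problem \cite{McG73,Mos73}; they were used to produce Arnold diffusion in \cite{DKRS19}. We use a scattering map in the sense of \cite{DLS08}, and we shadow its orbits by means of recurrence, as in \cite{GLS20}. A spatially constant homoclinic orbit of a Klein--Gordon equation on a manifold was studied in \cite{GJT14}. The passage from repeated finite growth to one unbounded orbit is as in \cite{Han14}. The main new step is the variational argument of Section \ref{sec:chains}.
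\end{enumerate}

\medskip
\noindent{\bf 1.5. Scheme of the proof.}
\begin{enumerate}
\item Along a parabolic solution, $\Pi u$ is asymptotic to a free wave. In Section \ref{sec:scattering} we define a map $S$ from incoming to outgoing waves. It describes true solutions on a set $\cZ$.

\item In Section \ref{sec:linear} we show that $\cZ$ is a hypersurface in a certain cone, and that it can be reached by adjusting the phase of a single mode.

\item In Section \ref{sec:high} we show that, if finitely many low modes are excited, the differential of $S$ couples each high mode to a higher one, with a coefficient which is only polynomially small.

\item We then consider chains in which one alternately changes the phases of the modes and applies $S$. Time reversal is a change of phases, so every step can be undone, and undoing it slightly imperfectly produces a small displacement. Suppose that the states reached by chains were bounded. We maximize the $\ell^1$ norm of the high modes on their closure. At a maximum, coupled modes must have nearly equal amplitudes, which is impossible for a decaying sequence. This is Section \ref{sec:chains}.

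\item By nonresonance, a long excursion can produce any change of phases up to a small error. Hence chains are shadowed by true solutions. In Section \ref{sec:shadow} we prove this and deduce Theorem \ref{thm:main}.
\end{enumerate}
Proposition \ref{prop:generic} is proved in Appendix \ref{app}.

\section{Notation and functional setting}

\subsection{Notation}
We normalize the measure of $M$ to have total mass one, and we fix real orthonormal eigenfunctions $\ph_k$ with $\La\ph_k=\om_k\ph_k$, where $\La=\sqrt{-\Delta}$. By Weyl's law, $\#\{k:\om_k\le\om\}\le C\om^d$. Let $X^\sigma$ be the space of complex valued $z=\sum_{k\ge1}z_k\ph_k$ with
\[
\|z\|_\sigma^2=\sum_k\om_k^{2\sigma-1}|z_k|^2<\infty,
\]
regarded as a real Hilbert space. Thus $X^{1/2}=\ell^2$. We put
\[
(z,z')=\Re\sum_k\ol{z_k}z_k',\qquad\cE(z)=\tfrac12\|z\|_1^2,
\]
and from now on we fix
\[
r=d+1,\qquad s=4r+3=4d+7.
\]
It is enough to prove Theorem \ref{thm:main} for this $s$. Note that $H^\sigma(M)$ is an algebra for $\sigma\ge d$, and that $\sum_k|z_k|\le C\|z\|_d$.

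Let $\T$ be the group of all rotations $(z_k)\mapsto(e^{i\theta_k}z_k)$, and let $R^j_\theta$ be the rotation of the $j$-th coordinate alone. Clearly $\bar z\in\T z$. If $g$ is nonresonant and $z$ is smooth, Kronecker's theorem shows that
\begin{equation}\label{kronecker}
\{e^{-it\La}z:t\ge T\}\ \text{ is dense in $\T z$ in the $C^\infty$ topology, for every }T.
\end{equation}
This is our only use of nonresonance.

\subsection{Adapted variables}
Given a solution of \eqref{NLW}, set
\[
p=\av u,\qquad w=\Pi u,\qquad a=\La^{1/2}w+i\La^{-1/2}\partial_tw,\qquad y=e^{it\La}a.
\]
The norm $\|a\|_\sigma=\|y\|_\sigma$ is equivalent to $\|w\|_{H^\sigma}+\|\partial_tw\|_{H^{\sigma-1}}$. With $J(t)y=\La^{-1/2}\Re(e^{-it\La}y)$, the equation becomes
\begin{equation}\label{system}
p''=-\av{W'(p+w)},\qquad y'=-ie^{it\La}\La^{-1/2}\Pi W'(p+w),\qquad w=J(t)y.
\end{equation}
This is an ordinary differential equation in $\R^2\times X^\sigma$ for each $\sigma\ge d$. By Moser's composition estimate,
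\begin{equation}\label{tame}
\|y'\|_\sigma\le C_\sigma e^{-p}\|y\|_\sigma\qquad\text{if }p\ge-1,\ \|y\|_d\le1,\ \sigma\ge d.
\end{equation}
In this region smooth data give smooth solutions, which depend continuously on the data in $C^\infty$ on compact time intervals. Time reversal acts by $(p,p',a)\mapsto(p,-p',\bar a)$.

We shall use the formulas
\begin{equation}\label{V0}
V_0:=W''(q)=\frac8{(1+t^2)^2}-\frac2{1+t^2},\qquad W'''(q)=\frac2{1+t^2}-\frac{16}{(1+t^2)^2}.
\end{equation}

\section{Parabolic solutions and the scattering map}\label{sec:scattering}

\subsection{The parabolic manifold}
We refer to the solution with $p(0)=p_0$, $p'(0)=0$ and $a(0)=x$ as the solution \emph{launched from} $(p_0,x)$.

\begin{proposition}\label{prop:parabolic}
There is $h_0>0$ with the following property. For $\|x\|_d<h_0$ there is a unique number $P(x)$ such that the solution launched from $(P(x),x)$ has $(p-q,y)$ in a fixed small ball of $C_b([0,\infty);\R\times X^d)$. The limit $S_+(x)=y(+\infty)$ exists. Moreover:
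\begin{itemize}
\item[(i)] For $\sigma\in\{d,r\}$, the maps $x\mapsto(p-q,y)$, $P$ and $S_+$ are analytic on the ball $\|x\|_\sigma<h_0$ of $X^\sigma$, with bounded derivatives of each order. The map $S_+$ is a local diffeomorphism fixing $0$, and $\sup|p-q|\le C\|x\|_d^2$.
\item[(ii)] For each $\sigma\ge d$, the norms $\|y(t)\|_\sigma$, $0\le t\le\infty$, are comparable.
\item[(iii)] The energy \eqref{energy} of the solution equals $\cE(S_+(x))$.
\end{itemize}
\end{proposition}

\begin{proof}
The equation $\eta''+V_0\eta=0$ has the odd solution $q'=2t/(1+t^2)$. It also has an even solution $\eta_2$ with $q'\eta_2'-q''\eta_2=1$, which grows like $t^2$. If $|f|\le(1+t^2)^{-1}$, then
\[
(\mathcal Gf)(t)=-\eta_2(t)\int_t^\infty q'f-q'(t)\int_0^t\eta_2f
\]
is bounded by a constant. It is the only bounded solution of $\eta''+V_0\eta=f$ on $[0,\infty)$ with $\eta'(0)=0$. With $p=q+\eta$, our problem is therefore
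\begin{equation}\label{fixed}
\begin{aligned}
\eta&=\mathcal G\big[W'(q)+V_0\eta-\av{W'(q+\eta+Jy)}\big],\\
y(t)&=x-i\int_0^te^{i\tau\La}\La^{-1/2}\Pi W'(q+\eta+Jy)\,d\tau.
\end{aligned}
\end{equation}
Since $e^{-q}=2/(1+t^2)$, the right hand side is analytic on $C_b([0,\infty);\R\times X^\sigma)$. At the origin, the derivative of its first line vanishes, because $\av{Jy}=0$. The derivative of its second line is a Volterra operator in $y$ with integrable kernel. The implicit function theorem gives existence, uniqueness and (i). It also shows that the linearization of \eqref{fixed} has a uniformly bounded inverse for small $x$.

Statement (ii) follows from \eqref{tame} and Gronwall's inequality, since, $p$ being given, the equation for $y$ can be solved from $t=0$ or from $t=+\infty$. Statement (iii) follows because $p\to\infty$ and $p'\to0$.
\end{proof}

By (ii) and interpolation, $S_+$ and its local inverse preserve smoothness and are continuous in $C^\infty$.

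We next describe the solutions launched from nearby points. They reach the level $p=3$ with $p'>0$. As long as $p\ge3$ and $\|y\|_d$ is small,
\begin{equation}\label{far}
p''=-G(t)e^{-p},\qquad G=1-e^{-p}+O(\|y\|_d^2)\in[\tfrac12,2].
\end{equation}
Thus $p$ is concave, and $p'$ is bounded because $d(p'^2/2)=-Ge^{-p}dp$. Since $\int e^{-p}dt\le2\int|p''|\,dt$, estimate \eqref{tame} shows that $y$ does remain small, and that each of its norms changes by a bounded factor. There are three possibilities:
\begin{itemize}
\item the solution is \emph{returning}: $p'$ vanishes at a finite time, and $p$ then decreases to $3$;
\item it is \emph{escaping}: $p'$ tends to a positive limit;
\item it is \emph{parabolic}: $p'>0$ and $p'\to0$, so that $p\to\infty$.
\end{itemize}
Integration of \eqref{far} shows that the solution is not escaping if and only if
\begin{equation}\label{speed}
|p'|\le2e^{-p/2}\quad\text{throughout its stay in }\{p\ge3\}.
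\end{equation}
Consequently, escaping is an open condition on $(p_0,x)\in\R\times X^d$. So is returning, and the maximal height is locally bounded among returning solutions.

\begin{lemma}\label{lem:three}
There is $\ell>0$ such that, if $h_0$ is small enough, $\|x\|_d<h_0$ and $|p_0-q(0)|\le\ell$, then the solution launched from $(p_0,x)$ is returning for $p_0>P(x)$, parabolic for $p_0=P(x)$, and escaping for $p_0<P(x)$.
\end{lemma}

\begin{proof}
For $x=0$ this follows from $W(q(0))=0$ and $W'(q(0))=-2$. By openness, it holds for small $x$ at the endpoints $p_0=q(0)\pm\ell$. By connectedness, it remains to show that $P(x)$ is the only parabolic value.

Let $(p_{0,n},x_n)$ be parabolic, with $x_n\to0$. By openness of the other two conditions, $p_{0,n}\to q(0)$. So $p_n\to q$ locally uniformly, and $y_n\to0$ uniformly. Given $\eps>0$, choose $T$ large. For large $n$, \eqref{far} gives $p_n'^2=2(1+O(\eps))e^{-p_n}$ on $[T,\infty)$, that is,
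\[
e^{p_n(t)/2}=e^{p_n(T)/2}+(1+O(\eps))(t-T)/\sqrt2.
\]
The same holds for $q$. Hence $p_n-q\to0$ uniformly on $[0,\infty)$, and the uniqueness in Proposition \ref{prop:parabolic} gives $p_{0,n}=P(x_n)$ for large $n$.
\end{proof}

\subsection{The scattering map}
By time reversal, the solution launched from $(P(\bar x),x)$ is parabolic in the past, and $y(-\infty)=S_-(x):=\ol{S_+(\bar x)}$. For small $z$ we define
\[
x=S_-^{-1}(z),\qquad S(z)=S_+(x),\qquad c(z)=P(\bar x)-P(x),\qquad\cZ=\{c=0\}.
\]
If $z\in\cZ$, there is a solution $u_z$ which is parabolic in both time directions, with $y(-\infty)=z$ and $y(+\infty)=S(z)$. Since $\ol{S(z)}=S_-(\bar x)$, we have
\begin{equation}\label{reverse}
S\big(\ol{S(z)}\big)=\bar z,\qquad c\big(\ol{S(z)}\big)=-c(z).
\end{equation}
Comparing the energies of the solutions launched from $(P(x),x)$ and $(P(\bar x),x)$, with $w_0=J(0)x$, we find
\begin{equation}\label{D}
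\begin{aligned}
D(z):=\cE(S(z))-\cE(z)&=\av{W(P(x)+w_0)-W(P(\bar x)+w_0)}\\
&=\big(2+O(\|z\|_d)\big)\,c(z).
\end{aligned}
\end{equation}
So $\cZ$ is the set on which $S$ preserves the energy of the free wave.

\section{Linearization along the constant solution}\label{sec:linear}

For $\om>0$, let $\psi(t,\om)$ solve
\begin{equation}\label{jost}
\psi''+(\om^2+V_0)\psi=0,\qquad\psi=e^{i\om t}+o(1)\quad\text{as }t\to-\infty.
\end{equation}
Then $\psi=A(\om)e^{i\om t}+B(\om)e^{-i\om t}+o(1)$ as $t\to+\infty$, and $|A|^2-|B|^2=1$. We also set
\[
\Phi(\om,\nu)=\int_\R W'''(q(t))\,\psi(t,\om)\,e^{-i\nu t}\,dt.
\]

\begin{lemma}\label{lem:ode}
There is $\eps_0\in(0,1/10)$ such that, for all sufficiently large $\om$,
\begin{itemize}
\item[(i)] $B(\om)\ne0$;
\item[(ii)] $\Phi(\om,\nu)\ne0$ whenever $|\nu-\om|\le3\eps_0\om$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $m=e^{-i\om t}\psi$ satisfies
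\begin{equation}\label{volterra}
m(t)=1-\int_{-\infty}^t\frac{1-e^{-2i\om(t-\tau)}}{2i\om}V_0(\tau)m(\tau)\,d\tau.
\end{equation}

(i) Since $\int V_0=2\pi$, we get $A(\om)=1+i\pi/\om+O(\om^{-2})$. In particular $A\ne1$ for large $\om$. In the complex plane $V_0=O(|t|^{-2})$ at infinity. Hence the equation in \eqref{jost} has a holomorphic solution $f$ on $\{\Im t\ge0,\ |t|>2\}$ with $e^{-i\om t}f\to1$ at infinity \cite[Chapter 7]{Olv74}. We have $\psi=f$ on $(-\infty,-2)$. If $B=0$, then $\psi=Af$ on $(2,\infty)$. This means that $A$ is an eigenvalue of the monodromy around $t=i$. But $V_0\sim-2(t-i)^{-2}$, so $i$ is a regular singular point with exponents $2$ and $-1$. Both eigenvalues of the monodromy therefore equal $1$, a contradiction.

(ii) Put $\lambda=\om-\nu$ and $\gamma=(2+|\lambda|)^{-1}$. Integrating along horizontal lines in \eqref{volterra} extends $m$ holomorphically to $|\Im t|<1$. On the lines $|\Im t|\le1-\gamma$, the integrals of $|V_0|$ and $|W'''(q)|$ are at most $C/\gamma$. So $|m-1|\le C/(\om\gamma)$ there, provided $\om\gamma\ge1$. We compute the Fourier transform of $W'''(q)$ from \eqref{V0}, and we shift the contour to $\Im t=\pm(1-\gamma)$ in the term containing $m-1$. This gives
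\[
\Phi(\om,\nu)=-\pi e^{-|\lambda|}\Big(6+8|\lambda|+O\big((2+|\lambda|)^2/\om\big)\Big),
\]
and (ii) follows.
\end{proof}

The solution of the linearized equation with incoming wave $z$ is
\begin{equation}\label{wlin}
w^{\rm lin}_z(t)=\sum_k\om_k^{-1/2}\Re\big(\ol{z_k}\,\psi(t,\om_k)\big)\ph_k.
\end{equation}
Writing $A_k=A(\om_k)$ and $B_k=B(\om_k)$, we obtain
\begin{equation}\label{S0}
(dS(0)z)_k=\ol{A_k}z_k+B_k\ol{z_k}.
\end{equation}
Hence $D=D_2+D_3$, where
\begin{equation}\label{D2}
D_2(z)=\sum_k\om_k\Big(|B_k|^2|z_k|^2+\Re\big(\ol{A_kB_k}\,z_k^2\big)\Big)
\end{equation}
and $D_3$ is analytic near $0$ in $X^d$ and vanishes to third order.

We fix an index $\star$ with $B_\star\ne0$ and consider the $\T$-invariant cone
\[
\cV=\big\{z:\ \|z\|_r<h_1,\ \ \|z-z_\star\ph_\star\|_r<\kappa|z_\star|\big\}.
\]

\begin{lemma}\label{lem:cone}
Let $\kappa$ and $h_1$ be small enough, and let $z\in\cV$. Each of the functions $\theta\mapsto D(R^\star_\theta z)$ and $t\mapsto D(e^{-it\La}z)$ has zeros. At every zero, its derivative has modulus at least $C^{-1}|z_\star|^2$.
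\end{lemma}

\begin{proof}
In both cases the term $k=\star$ of \eqref{D2} equals
\[
\om_\star|B_\star||z_\star|^2\big(|B_\star|+|A_\star|\cos\vartheta\big),
\]
where $\vartheta$ is a nonconstant affine function of the variable. This has zeros, all simple, because $0<|B_\star|<|A_\star|$. The other terms of $D$ and their first derivatives are $O((\kappa^2+h_1)|z_\star|^2)$. For the derivative in $t$ we use $\|\La z\|_d=\|z\|_r$.
\end{proof}

By the implicit function theorem, near each point of $\cZ\cap\cV$ there is a smooth retraction
\[
\pi(z)=R^\star_{\theta(z)}z\in\cZ,\qquad\theta=0\ \text{ on }\cZ.
\]
It is defined on a ball of $X^r$. The radius of the ball and the bounds on the derivatives of $\pi$ depend only on a lower bound for $|z_\star|$.

\section{Analysis of the high frequencies}\label{sec:high}

\subsection{The differential of the scattering map}
For $z\in\cZ$ put $V_z=W''(u_z)$. We consider the linearization of \eqref{system} with the mean frozen:
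\begin{equation}\label{lin}
\xi'=\cA_z(t)\xi,\qquad\cA_z(t)\xi=-ie^{it\La}\La^{-1/2}\Pi\big(V_z(t)J(t)\xi\big).
\end{equation}
Multiplication by a function in $H^d$ is bounded on $H^\sigma$ for $|\sigma|\le d$. Thus
\begin{equation}\label{Abound}
\|\cA_z(t)\|_{X^\sigma\to X^{\sigma+1}}\le C(1+t^2)^{-1},\qquad|\sigma|\le d.
\end{equation}
Let $\cM_z:\xi(-\infty)\mapsto\xi(+\infty)$ be the scattering operator of \eqref{lin}. It is real linear. As an operator on $\ell^2$ it is a Lipschitz function of $z\in\cZ$ for the norm of $X^r$. Equation \eqref{lin} is a wave equation with a real potential, so $\cM_z$ is symplectic. Together with time reversal, this gives
\begin{equation}\label{sympl}
(i\cM_z\xi,\cM_z\xi')=(i\xi,\xi'),\qquad\ol{\cM_\zeta\bar\xi}=\cM_z^{-1}\xi\quad\text{for }\zeta=\ol{S(z)}.
\end{equation}

\begin{lemma}\label{lem:frozen}
Let $z\in\cZ\cap\cV$ and $\xi\in\C\ph_j$. Then
\[
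\|d(S\circ\pi)(z)\xi-\cM_z\xi\|_r\le C\om_j^{-s}|\xi_j|,
\]
where $C$ depends on an upper bound for $\|z\|_s$ and a lower bound for $|z_\star|$.
\end{lemma}

\begin{proof}
Take $|\xi_j|=1$, and let $\xi(t)$ solve \eqref{lin} with $\xi(-\infty)=\xi$. By Proposition \ref{prop:parabolic}(ii), $\|V_z(t)\|_{H^s}\le C(1+t^2)^{-1}$. So \eqref{Abound} also holds for $\sigma=-s$, and $\|\xi(t)\|_{-s}\le C\om_j^{-s}$. It follows that
\[
|\av{V_zJ\xi(t)}|\le C\om_j^{-s}(1+t^2)^{-1}.
\]
This mean is the only error made by inserting $(0,\xi(t))$ in the linearization of \eqref{system}. We apply the bounded inverse of the linearization of \eqref{fixed} on each half-line. With $x=S_-^{-1}(z)$, we get
\[
\|dS_\pm(x)\xi(0)-\xi(\pm\infty)\|_r+|dP(x)\xi(0)|+|dP(\bar x)\ol{\xi(0)}|\le C\om_j^{-s}.
\]
Hence $dS(z)\xi-\cM_z\xi$ and $dc(z)\xi$ are $O(\om_j^{-s})$. The second bound implies $\|d\pi(z)\xi-\xi\|_r\le C\om_j^{-s}$.
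\end{proof}

\subsection{Products of eigenfunctions}
For $L>0$ define the finite sets
\[
\cB=\{b:|\om_b-L|\le\eps_0L\},\qquad I_j=\{k:|\om_k-\om_j-L|\le\eps_0L\}.
\]

\begin{lemma}\label{lem:products}
If $L$ is large enough, then
\[
\liminf_{j\to\infty}\ \sum_{b\in\cB}\sum_{k\in I_j}\av{\ph_b\ph_j\ph_k}^2>0.
\]
\end{lemma}

\begin{proof}
We use three standard facts, for which see \cite{Zwo12}.
\begin{itemize}
\item (Egorov.) For $f\in C^\infty(M)$, $e^{it\La}fe^{-it\La}$ is a smooth family of pseudodifferential operators of order zero. Its principal symbol at the initial covector of a unit speed geodesic $\gamma$ is $f(\gamma(t))$.
\item (G{\aa}rding.) If $T$ is a self-adjoint pseudodifferential operator of order zero, then $\liminf_j\av{\ph_jT\ph_j}$ is at least the minimum of its principal symbol.
\item (Functional calculus.) If $\big||d\phi|-1\big|\le\eps_0/2$ on the support of a smooth function $f$, then $fe^{iL\phi}$ differs from its projection on $\operatorname{span}\{\ph_b:b\in\cB\}$ by $O(L^{-\infty})$ in the supremum norm. This is uniform for $f,\phi$ bounded in $C^\infty$.
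\end{itemize}

Fix $\Theta\in C_c^\infty(-1,1)$ with $0\le\Theta\le\Theta(0)=1$, and write $\Theta(\nu)=\int K(t)e^{i\nu t}dt$. Set $K_L(t)=\eps_0L\,K(\eps_0Lt)e^{-iLt}$ and
\[
T_b=\int K_L(t)\,e^{it\La}\ph_be^{-it\La}\,dt,\qquad F_\gamma(f)=\int K_L(t)f(\gamma(t))\,dt.
\]
Then
\[
T_b\ph_j=\Theta\Big(\frac{\La-\om_j-L}{\eps_0L}\Big)(\ph_b\ph_j),
\]
so the sum in the lemma is at least $\sum_b\|T_b\ph_j\|_{L^2}^2$. Restricting the integrals to a long finite interval changes $T_b$ by little in operator norm, and changes $F_\gamma(\ph_b)$ by little uniformly in $\gamma$. The first two facts therefore give
\[
\liminf_j\sum_{b\in\cB}\|T_b\ph_j\|_{L^2}^2\ge\min_\gamma\sum_{b\in\cB}|F_\gamma(\ph_b)|^2.
\]

It remains to see that no $F_\gamma$ vanishes on the span of the $\ph_b$, $b\in\cB$. In normal coordinates at $\gamma(0)$, let $\phi$ be the coordinate in the direction $\gamma'(0)$, so that $\phi(\gamma(t))=t$ for small $t$. Let $f$ be a cutoff equal to $1$ near $\gamma(0)$ and supported in a ball of small fixed radius. The kernels $K_L$ are bounded in $L^1$ and concentrate at $0$. Thus $F_\gamma(fe^{iL\phi})\to\int K=1$ as $L\to\infty$, uniformly in $\gamma$. By the third fact, the same is true for the projection of $fe^{iL\phi}$.
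\end{proof}

\subsection{Every high mode is coupled to a higher one}
We fix $L\ge2$ so large that Lemma \ref{lem:products} holds, that Lemma \ref{lem:ode} applies to every $\om_b$ with $b\in\cB$, and that $\star\notin\cB$. Define
\[
\cU=\big\{z:\ h<|z_\star|<2h,\ \ \|z-z_\star\ph_\star\|_r<\kappa_1h,\ \ |z_b|>\kappa_2h\ \text{ for }b\in\cB\big\}.
\]
This set is $\T$-invariant and open in $X^r$. By \eqref{S0}, we can fix $\kappa_1$ so that
\begin{equation}\label{UV}
\cU\subset\cV,\qquad S(\cU)\subset\cV,\qquad|S(z)_\star|\ge C^{-1}h\ \text{ on }\cU
\end{equation}
for all small $h$. We then fix $\kappa_2>0$, independent of $h$, so that $\cU$ is not empty.

For $z\in\cZ$ write $(\cM_z\xi)_j=\sum_k(\alpha_{jk}\xi_k+\beta_{jk}\ol{\xi_k})$, and set
\[
\Gamma_{jk}(z)=\ol{\alpha_{jj}}\,\alpha_{jk}+\beta_{jj}\,\ol{\beta_{jk}}.
\]

\begin{proposition}\label{prop:coupling}
Let $h$ be small enough. There are $c_0,N_0>0$ such that, for every $z^0\in\cU$ and every $j$ with $\om_j\ge N_0$, one can find $z\in\T z^0\cap\cZ$ and $k$ with
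\[
1\le\om_k-\om_j\le2L,\qquad|\Gamma_{jk}(z)|\ge c_0\,\om_j^{-r}.
\]
\end{proposition}

\begin{proof}
Define
\[
V_{jk}(z)=\int_\R e^{-it(\om_k-\om_j)}\av{V_z(t)\ph_j\ph_k}\,dt.
\]
By \eqref{Abound} with $\sigma=1/2$ and $\sigma=3/2$, the operator $\cM_z-\mathrm{Id}$ gains one derivative on $\ell^2$, and $\cM_z-\mathrm{Id}-\int\cA_z\,dt$ gains two. Hence the $j$-th rows of $\alpha-\mathrm{Id}$ and $\beta$ are $O(\om_j^{-1})$ in $\ell^2$, and
\begin{equation}\label{born}
\Gamma_{jk}(z)=-\frac{i\,V_{jk}(z)}{2\sqrt{\om_j\om_k}}+O(\om_j^{-2})\quad\text{in }\ell^2(k\in I_j).
\end{equation}
By Proposition \ref{prop:parabolic}(i), for $z\in\cU\cap\cZ$,
\begin{equation}\label{Vexp}
\|V_z-V_0-W'''(q)w^{\rm lin}_z\|_{L^\infty(M)}\le Ch^2(1+t^2)^{-1}.
\end{equation}

Let $b\in\cB$ and $\zeta\in\{z^0_b,iz^0_b\}$. By Lemma \ref{lem:cone} there is $z^+\in\T z^0\cap\cZ$ with $z^+_b=\zeta$. Changing the sign of this coordinate leaves $D_2$ unchanged, and so changes $D$ by $O(h^3)$. A rotation of the mode $\star$ by an angle $O(h)$ brings us back to $\cZ$. We obtain $z^-\in\T z^0\cap\cZ$ with
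\[
\|z^+-z^--2\zeta\ph_b\|_r\le Ch^2.
\]
By \eqref{wlin} and \eqref{Vexp}, with $\nu=\om_k-\om_j$,
\[
V_{jk}(z^+)-V_{jk}(z^-)=\om_b^{-1/2}\Big(\bar\zeta\,\Phi(\om_b,\nu)+\zeta\,\ol{\Phi(\om_b,-\nu)}\Big)\av{\ph_b\ph_j\ph_k}+O(h^2)
\]
in $\ell^2(I_j)$, uniformly in $j$. Add the identity for $\zeta=z_b^0$ to $i$ times the identity for $\zeta=iz^0_b$. The right hand side becomes
\[
2\om_b^{-1/2}\,\ol{z^0_b}\,\Phi(\om_b,\nu)\av{\ph_b\ph_j\ph_k}+O(h^2).
\]

By Lemma \ref{lem:ode}(ii) and compactness, $|\Phi(\om_b,\nu)|$ is bounded below for $b\in\cB$ and $|\nu-L|\le\eps_0L$. For large $j$, choose $b$ using Lemma \ref{lem:products}. Then one of the four points $z$ just constructed satisfies
\[
\|V_{j\cdot}(z)\|_{\ell^2(I_j)}\ge C^{-1}h-Ch^2\ge(2C)^{-1}h.
\]
We conclude from \eqref{born}, since $\#I_j\le C\om_j^d$ and $1+d/2\le r$.
\end{proof}

From now on $h$ is fixed, and constants may depend on it.

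\section{Construction of unbounded chains}\label{sec:chains}

\begin{definition}
A \emph{step} leads from $z$ to $z'$ if there is $\zeta\in\T z\cap\cV\cap\cZ$ with $z'\in\T S(\zeta)$. We denote by $\cR(z)$ the union of $\T z$ and of all states obtained from $z$ by finitely many steps.
\end{definition}

If $z$ is smooth, so are all elements of $\cR(z)$.

\begin{theorem}\label{thm:chains}
Let $z^0\in\cU$ be smooth, with $z^0_k\ne0$ for all $k$. Then $\cR(z^0)\cap\cU$ is unbounded in $X^s$.
\end{theorem}

\begin{proof}
Suppose that this set is bounded, and let $\cK$ be its closure in $X^r$. Then $\cK$ is compact in $X^r$, bounded in $X^s$ and $\T$-invariant. The constants below may depend on $\cK$.

\medskip
\noindent{\bf Step 1: Small displacements inside $\cK$.}
For $z\in\cU\cap\cZ$, an index $j$ and small $\phi\in\R$, set
\[
\cL^j_\phi(z)=\ol{S\Big(\pi\big(R^j_\phi\,\ol{S(z)}\big)\Big)}.
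\]
By \eqref{reverse} and \eqref{UV} this is well defined, and $\cL^j_0(z)=z$. Since conjugation preserves $\T$-orbits, $\cL_\phi^j(z)$ is obtained from $z$ in two steps.

If also $z\in\cK$, then $\cL^j_\phi(z)\in\cK$ for small $\phi$. Indeed, let $z_n\in\cR(z^0)\cap\cU$ tend to $z$. The states $\cL^j_\phi(\pi(z_n))$ belong to $\cR(z^0)$ and tend to $\cL^j_\phi(z)$, which lies in the open set $\cU$.

We compute
\begin{equation}\label{Y}
Y(z):=\partial_\phi\cL^j_\phi(z)\big|_{\phi=0}=Q_z\big(S(z)_j\big),
\end{equation}
where $Q_z:\C\to X^r$ is the real linear map
\[
Q_z(v)=\ol{d(S\circ\pi)\big(\ol{S(z)}\big)(i\bar v\ph_j)}.
\]
Its norm and its Lipschitz constant in $z\in X^r$ are $O(\om_j^r)$. By Lemma \ref{lem:frozen} and \eqref{sympl}, on bounded subsets of $X^s$,
\begin{equation}\label{Q}
\|Q_z(v)-\cM_z^{-1}(-iv\ph_j)\|_r\le C\om_j^{-s}|v|.
\end{equation}

\medskip
\noindent{\bf Step 2: A maximization problem.}
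Choose a smooth $\T$-invariant function $\chi\ge0$ on $X^r$, with bounded derivatives and with $\{\chi>0\}=\cU$. A product of cutoffs in $|z_\star|^2$, $|z_b|^2$ and $\|z-z_\star\ph_\star\|_r^2$ will do. Let $N\ge N_0$ be larger than $\om_\star$ and $2L$. It will be taken large in terms of $\cK$ only. Put
\[
f(z)=\sum_{\om_l\ge N}|z_l|.
\]
This is a Lipschitz function on $X^r$. Let $\hat z$ maximize $\chi f$ on $\cK$. The maximum is positive, since $\chi(z^0)f(z^0)>0$. In particular $\hat z\in\cU$. Every point of $\T\hat z$ is also a maximum. We write
\[
\rho_l=|\hat z_l|\le C\om_l^{1/2-s},\qquad\mu=f(\hat z)/\chi(\hat z).
\]
We have no bound for $\mu$, and the constants $C$ will not depend on it or on $N$.

Let $z\in\T\hat z\cap\cZ$ and $Y=Y(z)$. The one-sided derivatives of $f$ at $z$ in the directions $\pm Y$ are
\[
\pm\sum_{\om_l\ge N,\ z_l\ne0}\Re\frac{\ol{z_l}\,Y_l}{|z_l|}+\sum_{\om_l\ge N,\ z_l=0}|Y_l|.
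\]
By Step 1, both one-sided derivatives of $\chi f$ are nonpositive. Adding them shows that the last sum vanishes. It then follows that
\begin{equation}\label{critical}
(n,Y(z))+\mu\,d\chi(z)Y(z)=0.
\end{equation}
Here $n_l=0$ for $\om_l<N$. For $\om_l\ge N$, $n_l$ is \emph{any} complex number of modulus one with $z_l=\rho_ln_l$. Note that $|(n,\xi)|\le C\|\xi\|_r$.

\medskip
\noindent{\bf Step 3: Coupled modes have nearly equal amplitudes.}
Let $\om:=\om_j\ge N$. Apply Proposition \ref{prop:coupling} to $\hat z$ and $j$, and let $z$ and $k$ be the resulting state and index. We claim that
\begin{equation}\label{claim}
|\rho_j-\rho_k|\le C\om^{-2}\rho+C\mu\,\om^{-2}\rho_k,\qquad\rho:=\max(\rho_j,\rho_k).
\end{equation}

Set the coordinates $j$ and $k$ of $z$ equal to zero and apply $\pi$. For $N$ large this gives a point $\tilde z\in\cU\cap\cZ$ with $\|\tilde z\|_s\le C$ and $\|\tilde z-z\|_r\le C\om^{r-s}$. Put $\cM=\cM_{\tilde z}$ and $\Gamma=\Gamma_{jk}(\tilde z)$. Since $\cM_z$ is Lipschitz in $z$,
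\begin{equation}\label{Gamma}
|\Gamma|\ge\tfrac12c_0\,\om^{-r}.
\end{equation}
For arbitrary angles $\theta=(\theta_j,\theta_k)$ let
\[
\xi=\rho_je^{i\theta_j}\ph_j+\rho_ke^{i\theta_k}\ph_k,\qquad n'=e^{i\theta_j}\ph_j+e^{i\theta_k}\ph_k,\qquad z(\theta)=\pi(\tilde z+\xi).
\]
Then $z(\theta)\in\T\hat z\cap\cZ$. So \eqref{critical} holds at $z(\theta)$ with $n=\tilde n+n'$, where $\tilde n$ does not depend on $\theta$. We compute the Fourier coefficient of $e^{i(\theta_k-\theta_j)}$ in this identity.

Let $v_0=S(\tilde z)_j$, so that $|v_0|+\rho\le C\om^{1/2-s}$. By Taylor's formula and Lemma \ref{lem:frozen},
\[
S(z(\theta))_j=v_0+(\cM\xi)_j+O(\om^{-s}\rho+\om^{2r}\rho^2),\qquad\|Q_{z(\theta)}-Q_{\tilde z}\|\le C\om^{2r}\rho.
\]
Together with \eqref{Y} and \eqref{Q}, this gives
\[
Y(z(\theta))=Q_{\tilde z}(v_0)+\cM^{-1}\big(-i(\cM\xi)_j\ph_j\big)+O(\om^{3r+1-s}\rho)\quad\text{in }X^r.
\]
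Pair the two main terms with $\tilde n$ and $n'$. Three of the four pairings contain only the harmonics $1$, $e^{\pm i\theta_j}$ and $e^{\pm i\theta_k}$. By \eqref{sympl}, the fourth is
\[
\big(n',\cM^{-1}(-i(\cM\xi)_j\ph_j)\big)=\Re\Big(\ol{(\cM(in'))_j}\,(\cM\xi)_j\Big).
\]
Here, with sums over $l\in\{j,k\}$,
\begin{align*}
(\cM(in'))_j&=i\sum_l\big(\alpha_{jl}e^{i\theta_l}-\beta_{jl}e^{-i\theta_l}\big),\\
(\cM\xi)_j&=\sum_l\rho_l\big(\alpha_{jl}e^{i\theta_l}+\beta_{jl}e^{-i\theta_l}\big).
\end{align*}
Multiplying out, we find that the coefficient of $e^{i(\theta_k-\theta_j)}$ is $\frac i2(\rho_j-\rho_k)\Gamma$.

It remains to treat the second term of \eqref{critical}. The quantity $d\chi\,Y$, evaluated at $\pi(\tilde z+\xi_j\ph_j+\xi_k\ph_k)$, is a smooth function $H(\xi_j,\xi_k)$ on the set $|\xi_j|\le\rho_j$, $|\xi_k|\le\rho_k$. Its second derivatives are $O(\om^{3r})$. It has the same coefficient of $e^{i(\theta_k-\theta_j)}$ as
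\[
H(\xi_j,\xi_k)-H(\xi_j,0)-H(0,\xi_k)+H(0,0)=O(\om^{3r}\rho_j\rho_k).
\]
Altogether,
\[
|\Gamma|\,|\rho_j-\rho_k|\le C\om^{3r+1-s}\rho+C\mu\,\om^{3r}\rho_j\rho_k.
\]
Now \eqref{claim} follows from \eqref{Gamma}, the bound on $\rho_j$, and $s=4r+3$.

\medskip
\noindent{\bf Step 4: The contradiction.}
We take $N$ so large that $CN^{-2}<1$ in \eqref{claim}. Then $\rho_j>0$ implies $\rho_k>0$, whatever the value of $\mu$. Since $f(\hat z)>0$ and $\om_k\ge\om_j+1$, there are nonzero amplitudes $\rho_j$ at arbitrarily high frequencies.

Let $N'\ge N$ be large, depending now on $\mu$. Since $\om_l\rho_l\to0$, we can choose $j$ which maximizes $\om_j\rho_j$ among the indices with $\om_j\ge N'$. This maximum is positive. The corresponding $k$ satisfies $\rho_k\le\rho_j$ by maximality, and so \eqref{claim} gives
\[
\om_k\rho_k\ge(\om_j+1)\big(1-C(1+\mu)\om_j^{-2}\big)\rho_j>\om_j\rho_j.
\]
This contradicts the choice of $j$.
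\end{proof}

\section{The shadowing argument}\label{sec:shadow}

We now turn chains into solutions. By the equivalence of norms, we may replace statement (1) of Theorem \ref{thm:main} by $\sup_t\|a(t)\|_r\le\delta$, with $\delta$ small. We assume that $h_1$ was chosen small compared with $\delta$, $h_0$ and $\ell$.

\begin{definition}
A smooth solution on $[0,\infty)$ is \emph{admissible} if $\sup_t\|a(t)\|_r<\delta$ and if, from some time $t_0\ge0$ on, it is the time translate of the solution launched from $(P(x),x)$, for some $x$ with $\|x\|_r<h_0$. We call $S_+(x)$ its \emph{final state}.
\end{definition}

\begin{theorem}\label{thm:shadow}
Let $g$ be nonresonant. Let $u$ be admissible with final state $z$, and let $\zeta\in\T z\cap\cV\cap\cZ$. Then there are admissible solutions whose initial data tend to those of $u$ and whose final states tend to $S(\zeta)$, both in $C^\infty$.
\end{theorem}

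We postpone the proof to Section \ref{sec:proofshadow}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove the following statement.

\smallskip
\noindent$(*)$ \emph{Let $\cO'$ be an open set of smooth data which contains the data of an admissible solution with final state in $\cU$. Then $\cO'$ contains the data of admissible solutions whose final states lie in $\cU$ and have arbitrarily large norm in $X^s$.}
\smallskip

We may assume that the given final state $z^0$ has no vanishing coordinate. Indeed, we can perturb it slightly in $C^\infty$, launch a solution at time $t_0$ from $(P(x),x)$ with $x=S_+^{-1}(z^0)$, and solve backwards to time $0$.

Let $\cF$ be the closure in $C^\infty$ of the union of the $\T$-orbits of the final states of all admissible solutions with data in $\cO'$. This set is $\T$-invariant, and we claim that it is invariant under steps. Let $\zeta\in\cF\cap\cV\cap\cZ$, and let $\zeta_n\to\zeta$ belong to the $\T$-orbits of such final states. For large $n$, Theorem \ref{thm:shadow} applies to $\pi(\zeta_n)$ and gives $S(\pi(\zeta_n))\in\cF$. Passing to the limit, $S(\zeta)\in\cF$.

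Hence $\cR(z^0)\subset\cF$. Since $\cU$ is open and $\T$-invariant, $(*)$ follows from Theorem \ref{thm:chains}.

The set $h^{-1}\cU$ does not depend on $h$. Fix a smooth element $z'$ of it. The solution launched from $(P(x),x)$ with $x=S_+^{-1}(hz')$ is admissible. Its data tend to $(q(0),0)$ in $C^\infty$ as $h\to0$, so we may assume that they belong to $\cO_0:=\cO$.

Using $(*)$ and continuous dependence, we choose inductively times $t_n\ge n$ and open sets $\cO_n$ with the following properties:
\begin{itemize}
\item $\ol{\cO_n}\subset\cO_{n-1}$, and $\cO_n$ has diameter at most $2^{-n}$ for a complete metric on $C^\infty\times C^\infty$;
\item $\cO_n$ contains the data of an admissible solution with final state in $\cU$;
\item every solution with data in $\cO_n$ exists and is smooth on $[0,t_n]$, satisfies $\|a(t)\|_r<\delta$ there, and has $\|a(t_n)\|_s>n$.
\end{itemize}
The last property can be arranged because, along an admissible solution, $\|a(t)\|_s$ tends to the norm of the final state. The sets $\cO_n$ have a common point, and the corresponding solution satisfies both statements of the theorem.
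\end{proof}

\subsection{Proof of Theorem \ref{thm:shadow}}\label{sec:proofshadow}
Translate time so that $t_0=0$, and let $x=S_+^{-1}(z)$. For small $\eps>0$, let $u_\eps$ be the solution launched from $(P(x)+\eps,x)$. It extends backwards to the original initial time, where its data tend to those of $u$ in $C^\infty$ as $\eps\to0$.

By Lemma \ref{lem:three}, $u_\eps$ is returning. Its maximal height $p_{\max}$ tends to infinity as $\eps\to0$, by continuous dependence. By \eqref{far}, when it comes back to $p=3$ we have
\[
\tfrac12p'^2+W(p)=W(p_{\max})+O(h_1^2),\qquad\|a\|_r\le Ch_1.
\]
It is then close to the descending branch of $q$. It therefore reaches a next turning point, at a time $T(\eps)$, with $p'=0$ and $p''>0$. Denote by $(p_\eps,x_\eps)$ the values of $(p,a)$ there. The functions $T$, $p_\eps$, $x_\eps$ are continuous for small $\eps>0$, and $T(\eps)\to\infty$ as $\eps\to0$. Moreover $|p_\eps-q(0)|\le\ell$. By \eqref{tame}, $\|a\|_r\le Ch_1$ on $[0,T(\eps)]$, and $x_\eps$ is bounded in every $X^\sigma$.

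\begin{lemma}\label{lem:return}
As $\eps\to0$,
\[
p_\eps-P(\ol{x_\eps})\to0,\qquad S_-(x_\eps)-e^{-iT(\eps)\La}z\to0\quad\text{in }C^\infty.
\]
\end{lemma}

\begin{proof}
By compactness, it is enough to consider sequences along which $(p_\eps,x_\eps)$ converges in $\R\times C^\infty$, say to $(p_*,x_*)$. The solution launched from $(p_\eps,\ol{x_\eps})$ is $u_\eps(T(\eps)-t)$. It is returning, with maximal height tending to infinity. So the solution launched from $(p_*,\ol{x_*})$ is neither escaping nor returning. Lemma \ref{lem:three} gives $p_*=P(\ol{x_*})$, which is the first assertion.

Let $y_\eps$ be the value of $y$ for $u_\eps$ at the time of maximal height. By \eqref{tame}, \eqref{far} and \eqref{speed}, the variation of $y$ in $X^\sigma$ during the time spent above a level $p_1\ge3$ is at most $C_\sigma e^{-p_1/2}$, uniformly in $\eps$. Below that level we have continuous dependence. Hence $y_\eps\to S_+(x)=z$. The same argument applies to $u_\eps(T(\eps)-t)$, and gives
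\[
\ol{e^{-iT(\eps)\La}y_\eps}\to S_+(\ol{x_*})=\ol{S_-(x_*)}.
\]
The second assertion follows.
\end{proof}

By Lemma \ref{lem:return} and the definition of $c$,
\begin{equation}\label{mismatch}
p_\eps-P(x_\eps)=c\big(e^{-iT(\eps)\La}z\big)+o(1).
\end{equation}
Fix a small $\tau>0$. By Lemma \ref{lem:cone} and \eqref{D}, the numbers $c(e^{\pm i\tau\La}\zeta)$ have opposite signs. By \eqref{kronecker} there are times $T_n\to\infty$ with $e^{-iT_n\La}z\to\zeta$.

Since $T$ is continuous and $T(\eps)\to\infty$ as $\eps\to0$, for large $n$ there is a compact interval of parameters which $T$ maps onto $[T_n-\tau,T_n+\tau]$, sending endpoints to endpoints. These intervals tend to $0$. By \eqref{mismatch}, $p_\eps-P(x_\eps)$ has opposite signs at the two endpoints. It therefore vanishes at some $\eps_n$ in the interval.

The solution $u_{\eps_n}$ is admissible. By Lemma \ref{lem:return}, its final state is
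\[
S_+(x_{\eps_n})=S(e^{-i\tau_n\La}\zeta)+o(1),\qquad|\tau_n|\le\tau.
\]
Letting first $n\to\infty$ and then $\tau\to0$ proves Theorem \ref{thm:shadow}. \qed

\appendix
\section{Proof of Proposition \ref{prop:generic}}\label{app}

Generic simplicity of the spectrum is due to Uhlenbeck \cite{Uhl76}. For rational independence we use analytic continuation through metrics with simple low spectrum, as in \cite{Tey99,PS10}.

Fix $K$ and $n\in\mathbb Z^K\setminus\{0\}$. Let $\mathcal S$ be the open set of metrics for which $\om_1<\dots<\om_{K+1}$, and put $F=\sum_{k\le K}n_k\om_k$. By Baire's theorem, it is enough to show that the open set $\mathcal S\cap\{F\ne0\}$ is dense.

This set contains some metric $g_1$. Indeed, by \cite{CdV87}, on a closed connected manifold of dimension at least two, any finite strictly increasing sequence of positive numbers is the beginning of the nonzero spectrum of some metric. Let $g_0$ be an arbitrary metric.

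Consider a metric for which one of the first $K$ nonzero eigenvalues is multiple. The first variation of the eigenvalue in the direction of a symmetric tensor $\dot g$ is a symmetric bilinear form $E_{\dot g}$ on the eigenspace. If $\dot g$ is trace free, then
\[
E_{\dot g}(\ph,\ph')=-\av{\dot g(\nabla\ph,\nabla\ph')}.
\]
By unique continuation, the gradient of a nonconstant eigenfunction is nonzero on an open dense set. In dimension $d\ge2$, the symmetric product of two nonzero vectors has a nonzero trace free part. So, for every orthonormal pair $\ph,\ph'$ in the eigenspace, some $\dot g$ satisfies $E_{\dot g}(\ph,\ph')\ne0$.

By compactness, finitely many tensors $\dot g$ suffice for all such pairs and all metrics on the segment $[g_0,g_1]$. Consider the finite dimensional affine space which contains the segment and these directions. The same tensors suffice on a convex open neighborhood $U$ of the segment in this space.

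At a point of $U\setminus\mathcal S$, apply this property to all rotations of a pair $\ph,\ph'$. We see that the two linear forms
\[
\dot g\mapsto E_{\dot g}(\ph,\ph'),\qquad\dot g\mapsto E_{\dot g}(\ph,\ph)-E_{\dot g}(\ph',\ph')
\]
are independent. They are the differentials of an off-diagonal entry, and of a difference of diagonal entries, of the smooth symmetric matrix which represents $-\Delta$ on the perturbed spectral subspace. So the nearby points of $U$ at which the eigenvalue keeps its multiplicity lie in a submanifold of codimension two.

Sorting the points by the index and the multiplicity of the eigenvalue, we cover the closed set $U\setminus\mathcal S$ by countably many submanifolds of codimension two. Hence $U\cap\mathcal S$ is connected and dense in $U$. The function $F$ is real analytic on $U\cap\mathcal S$, and $F(g_1)\ne0$. Thus $F\ne0$ on a dense subset of $U$, and $g_0$ lies in the closure of $\mathcal S\cap\{F\ne0\}$. \qed

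\end{document}
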